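\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\UU}{\mathbb U}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\title[The canonical degree of monodromy defective curves]{The optimal bound on the canonical degree of monodromy defective curves}
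\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a complex surface of general type and let $\rho$ be a real linear representation of $\pi_1(S)$. An irreducible curve $C\subset S$ is {\em $\rho$-defective} if the algebraic monodromy group of its normalization is not cocompact in that of $S$. Albanese defective curves are the simplest instance. We prove that $\rho$-defective curves satisfy Vojta's inequality with the conjectured optimal constant: $K_SC\le(4+\eps)(g(C)-1)$, with finitely many exceptions. In every dimension, we prove the corresponding optimal inequality for the one-dimensional components of Hodge loci. We also show that the bounds of Lu and of Mendes Lopes and Pardini for curves on irregular surfaces are attained.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth projective surface and let $\rho\colon\pi_1(S)\to\GL(r,\R)$ be a representation. Given an irreducible curve $C\subset S$ with normalization $\widetilde C$, denote by $G$ and $G_C$ the Zariski closures in $\GL(r,\R)$ of the images of $\pi_1(S)$ and $\pi_1(\widetilde C)$. We call $C$ {\em $\rho$-defective} if $G/G_C$ is not compact.

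If $\rho$ is the Hurewicz map to $H_1(S,\R)$, seen as a unipotent group, these are the Albanese defective curves of Mendes Lopes and Pardini. For such a curve, of geometric genus $g$, on a minimal surface of general type with $q\ge2$, they proved in \cite{MP} that
\begin{equation}\label{eq:MP}
K_SC\le 4K_S^2+2g-2.
\end{equation}
The general problem behind this result is a conjecture attributed to Vojta (\cite[Conjecture 5.2]{CR}, cf.\ \cite{ACG}). It predicts that, for every $\eps>0$, all the curves on a surface of general type satisfy
\begin{equation}\label{eq:V}
K_SC\le(4+\eps)(g-1)+b(S,\eps).
\end{equation}

Our main result is this conjecture for the defective curves of an arbitrary representation.

\begin{thm}\label{main}
Let $S$ be a smooth projective surface, let $H$ be an ample divisor, let $\rho\colon\pi_1(S)\to\GL(r,\R)$ be a representation and let $\eps>0$. Then:
\begin{enumerate}
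\item all but finitely many $\rho$-defective curves satisfy
$$K_SC\le4\max\{g(C)-1,0\}+\eps HC;$$
\item if $S$ is of general type, all but finitely many $\rho$-defective curves satisfy
$$K_SC\le(4+\eps)(g(C)-1).$$
\end{enumerate}
\end{thm}

The coefficient $4$ does not depend on the rank, and $\rho$ need not be semisimple, discrete or of geometric origin. The coefficient is optimal, because the Shimura curves used in \cite{ACG} to show that \eqref{eq:V} cannot be improved are defective (Example \ref{ex:hecke}).

For comparison, Miyaoka \cite{Mi} made Bogomolov's boundedness theorem \cite{Bog} effective by proving a linear bound for all curves when $K_S^2>c_2(S)$, with a coefficient larger than the conjectured one. Ciliberto and Roulleau \cite{CR} deduced from his work that \eqref{eq:V} holds, even with $3+\eps$, for curves with $C^2<0$. In general defective curves have positive self-intersection. By recent work of OpenAI and of Guo, Hou and Xie, every surface of general type contains only finitely many rational and elliptic curves (see \cite[\S1]{GHX1}), and the inequality in (i) holds for all but finitely many curves of genus $\le1$ (\cite[Theorem 1.3]{GHX2}).

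We do not prove \eqref{eq:V} for curves that are not defective, and to our knowledge it remains open. Unlike \eqref{eq:MP}, our bound is not effective, and the exceptions depend on $\rho$.

For integral representations any drop of the monodromy is enough.

\begin{cor}\label{cor:Z}
Let $S$ be a surface of general type and let $\rho\colon\pi_1(S)\to\GL(r,\Z)$ be a representation. Then \eqref{eq:V} holds, with $b$ depending also on $\rho$, for all the curves such that $\dim G_C<\dim G$.
\end{cor}

The central part of the proof works in every dimension. Consider a polarized variation of integral Hodge structure of weight $2k$ on a smooth projective variety. We call an irreducible curve a {\em Hodge curve} if one of its branches is an irreducible component of the locus where some local flat integral section has type $(k,k)$.

\begin{thm}\label{thm:hodge}
Let $X$ be a smooth projective variety of dimension $n$, with an ample divisor $H$ and a polarized variation of integral Hodge structure of even weight. For every $\eps>0$ there is a proper closed subset $X_\eps\subset X$ such that every Hodge curve $C\not\subset X_\eps$ satisfies
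\begin{equation}\label{eq:n}
K_XC\le n\max\{2g(C)-2,0\}+\eps HC.
\end{equation}
\end{thm}

Here too the coefficient is optimal, and it does not depend on the weight.

To prove these results we lift the curves to leaves of a foliation on a subvariety of a flat bundle. If they are Zariski dense, then the flat normal bundle of a general one is built from variations with at most three Hodge bundles. Moreover the curves meet the singular locus of the foliation in a negligible number of points. An Arakelov type inequality then bounds the degree of their normal bundle in $X$.

Several ideas are borrowed. That Zariski dense Hodge loci force small level is the theme of Baldi, Klingler and Ullmo \cite{BKU}. Our proof of the version we need is in the spirit of the differential approach to the Ax--Schanuel theorem \cite{BCFN}. The auxiliary section of Lemma \ref{lem:count} is modelled on algebraization arguments such as those of \cite{Bost}. The reduction of an arbitrary representation to the Hodge-theoretic case uses Simpson's $\CC^*$-action \cite{Si1} and, as in \cite{ES}, an infinitesimal neighbourhood of the limit representation.

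\medskip
Our last result concerns \eqref{eq:MP}. Its authors suggest that it may not be sharp, and that the coefficient of $K_S^2$, which also occurs in Lu's bound for elliptic curves \cite{Lu}, is too large. It is in fact optimal.

\begin{thm}\label{thm:sharp}
Equality holds in \eqref{eq:MP} for an Albanese defective curve on a minimal surface of general type with $q=2$ in each of the following cases:
\begin{enumerate}
\item $K_S^2=4$ and $g$ is any odd positive integer;
\item $g=1$ and $K_S^2$ is any positive multiple of $4$.
\end{enumerate}
\end{thm}

These surfaces are constructed in \S\ref{sec:examples}.

\medskip
\noindent{\bf Notation and conventions:}
We work over $\CC$. Curves are irreducible and $g(C)$ is the geometric genus. We write $a^+:=\max\{a,0\}$.

Local systems are complex and of finite rank unless otherwise stated. The flat bundle of a local system $\VV$ is $(V,D)$, and $A^{a,b}(V)$ is the space of $C^\infty$ forms of type $(a,b)$ with values in $V$. We often omit pull-backs from the notation. A vector, or a flat section along a curve, is {\em bounded} if its orbit under the fundamental group of the ambient variety is bounded. The bounded vectors form the largest unitary subsystem $\VV^b\subset\VV$.

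\section{Preliminaries}

This section contains the Hodge theory that we use, followed by two lemmas. Throughout, $X$ is a smooth projective variety.

A {\em grading} of a local system $\VV$ on $X$ is a $C^\infty$ decomposition $V=\bigoplus_pV^p$ such that
$$D A^0(V^p)\subset A^{1,0}(V^{p-1}\oplus V^p)\oplus A^{0,1}(V^p\oplus V^{p+1}).$$
The subbundles $F^p:=\bigoplus_{j\ge p}V^j$ are then holomorphic, and $DF^p\subset F^{p-1}\otimes\Omega^1_X$. The conjugate local system is graded by $(\overline V)^p:=\overline{V^{-p}}$. A graded local system is:
\begin{itemize}
\item a {\em variation} (a polarized complex variation of Hodge structure) if it has a flat Hermitian form for which the $V^p$ are orthogonal and definite of sign $(-1)^p$;
\item a {\em two-step variation} if it has a graded subsystem $\WW$ which is a variation and such that $\VV/\WW$ is unitary;
\item {\em real} if $\VV=\VV_\R\otimes\CC$ and $\overline{V^p}=V^{-p}$.
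\end{itemize}
A unitary local system is a variation concentrated in degree $0$.

\begin{prop}[see {\cite[\S1]{De}, \cite[\S4]{Si1}, \cite[\S2]{Zu}}]\label{prop:vhs}
Let $\WW$ be a variation on $X$. Then:
\begin{enumerate}
\item $\WW=\bigoplus_j\WW_j\otimes M_j$, where the $\WW_j$ are variations on pairwise non-isomorphic irreducible local systems and the $M_j$ are graded vector spaces. In particular the homogeneous components of a global flat section are flat.
\item If $X$ is a curve, every subsheaf of $\bigoplus_pF^p/F^{p+1}$ preserved by the Higgs field $\theta$ induced by $D$ has degree $\le0$.
\item Every class in $H^1(X,\WW)$ has a unique representative $\sum_p\omega_p$ such that each $\omega_p$ is closed and lies in $A^{1,0}(W^{p-1})\oplus A^{0,1}(W^p)$.
\end{enumerate}
\end{prop}

The forms in (iii) are the harmonic ones. The next statement describes the effect of multiplying the Higgs field by $t$ in the correspondence between local systems and semistable Higgs bundles with vanishing Chern classes.

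\begin{prop}[see {\cite[\S\S1, 3, 4]{Si1}, \cite[\S\S6, 7]{Si2}}]\label{prop:simpson}
On smooth projective varieties, the pull-back of a semisimple local system is semisimple. For $t\in\CC^*$ there is a rank-preserving exact self-equivalence $\VV\mapsto\VV_t$ of the category of local systems, which commutes with pull-back and fixes the unitary local systems. For $t\to0$, the class of $\VV_t$ in the character variety converges to the class of a variation.
\end{prop}

We call a local system {\em short} if each of its irreducible constituents underlies a variation concentrated in three consecutive degrees. Unitary local systems are short. Part (ii) below is proved by the usual argument for Arakelov inequalities (cf.\ \cite{VZ}).

\begin{lem}\label{lem:short}
Let $\TT$ be a local system on a smooth projective curve $B$ of genus $g$.
\begin{enumerate}
\item If $\TT$ is a subsystem of a two-step variation $\VV$ and $T\subset V^{-1}\oplus V^0\oplus V^1$, then $\TT$ is short.
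\item If $\TT$ is short, every coherent quotient of $T$ of rank $k$ has degree $\ge-k(2g-2)^+$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The quotient $\TT/(\TT\cap\WW)$ is unitary. By Proposition \ref{prop:vhs} (i), $\TT\cap\WW$ is a sum of subsystems $\WW_j\otimes m$ with $0\ne m\in M_j$. If $m$ has a nonzero component of degree $a$, then $W_j^p\neq0$ implies $|p+a|\le1$.

(ii) The assertion is clear for $g=0$, and it is stable under extensions. So assume that $g\ge1$ and that $\TT$ is a variation in three consecutive degrees. We have to show that the subbundles of $T^\vee$ have slope $\le2g-2$. It is enough to prove this for the Hodge bundles $E^p=F^p/F^{p+1}$ of $T^\vee$.

Let $L_0\subset E^p$ be the maximal destabilizing subbundle and let $\mu$ be its slope. Let $L_j\subset E^{p-j}$ be the image of $L_0\otimes K_B^{-j}$ under $\theta^j$. Then $L_3=0$, and the ranks $k_j$ of the $L_j$ satisfy $k_0\ge k_1\ge k_2$. Since $L_0$ is semistable, $\deg L_j\ge k_j(\mu-j(2g-2))$. Proposition \ref{prop:vhs} (ii), applied to $L_0\oplus L_1\oplus L_2$, gives
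$$\mu\le\frac{k_1+2k_2}{k_0+k_1+k_2}(2g-2)\le2g-2.\qedhere$$
\end{proof}

Given a local system $\VV$ on $X$, let $\pi\colon P\to X$ be the bundle of lines in $V\oplus\OO_X$. It is projective and contains the total space of $V$ as the complement of a divisor $P_\infty$. Over a small ball around $x\in X$, the flat structure gives a holomorphic projection $\pr$ from $P$ to the fibre $P_x$. We call the fibres of $\pr$ {\em plaques}. Their tangent spaces form an algebraic subbundle $\mathcal G\subset T_P$. A map from a curve to $P$ is {\em flat} if it is tangent to $\mathcal G$.

The following estimate contains no term involving the genus. This is what allows us to reach the optimal constant.

\begin{lem}\label{lem:count}
Let $Z\subset P$ be an irreducible subvariety of dimension $d$, let $L$ be ample on $Z$, let $\Sigma\subset Z$ be closed of dimension $\le d-2$ and let $M$ be a positive integer. There is a proper closed subset $Z'\subset Z$ with the following property.

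Let $s\colon B\to Z$ be a nonconstant flat map from a smooth projective curve, with $s(B)\not\subset Z'$. Assume that at a general point of $s(B)$ the intersection of $Z$ with the plaque has dimension $1$. Then
$$\#s^{-1}(\Sigma)\le\frac1M\deg s^*L.$$
\end{lem}

\begin{proof}
Identify $\Sigma$ with the graph of $\pi$ in $\Sigma\times X$. On an analytic neighbourhood $\Omega$ of this graph, parallel transport defines a holomorphic map $e\colon\Omega\to P$: the point $e(z,x)$ lies over $x$ in the plaque of $z$. Let $\Lambda$ be the union of the irreducible components of $e^{-1}(Z)$ of dimension $\le d-1$, and let $\II\subset\OO_\Lambda$ be generated by the ideal of $\Sigma$.

The sheaves $\II^j/\II^{j+1}$ are coherent on $\Sigma$. The exceptional divisor $E$ of the blow-up of $\II$ has dimension $\le d-2$. It is a closed subspace of the projective bundle of $\pi^*T_X|_\Sigma$, hence it is projective. For $j\gg0$ the sheaf $\II^j/\II^{j+1}$ is the direct image of $\OO_E(j)$. So there is a constant $c$ such that for all $m\ge1$ and $j\ge0$
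$$h^0(\Sigma,L^m\otimes\II^j/\II^{j+1})\le c(m+j)^{d-2}.$$
Therefore the requirement $e^*\sigma\in H^0(\Lambda,\II^{Mm}e^*L^m)$ imposes $O(m^{d-1})$ linear conditions on $\sigma\in H^0(Z,L^m)$. For $m\gg0$ there is a solution $\sigma\ne0$. Let $Z'$ be its zero set.

Let $p\in B$ be such that $z:=s(p)\in\Sigma$, and for $y$ near $p$ set $\gamma(y):=(z,\pi s(y))$. Since $s$ is flat, $e\gamma=s$. For general $y$, the fibre of $e^{-1}(Z)\to\Sigma$ has dimension $1$ at $\gamma(y)$, so $e^{-1}(Z)$ has dimension $\le d-1$ there. Hence $\gamma$ takes values in $\Lambda$. As $\gamma(p)\in\Sigma$, the nonzero section $s^*\sigma$ vanishes at $p$ to order $\ge Mm$. Summing over $p$ gives $Mm\cdot\#s^{-1}(\Sigma)\le m\deg s^*L$.
\end{proof}

\section{The proof of Theorem \ref{thm:hodge}}\label{sec:hodge}

We prove a more general statement, which is also the main ingredient of Theorem \ref{main}.

Let $\VV$ be a real two-step variation on $X$. We call a curve $C\subset X$ {\em special} if there are a connected finite \'etale cover $B\to\widetilde C$ and a real flat section $s$ of $F^0$ on $B$ with the following property: at a general point of $B$, the germ of the locus where the local flat extension of $s$ to $X$ lies in $F^0$ has dimension $1$. By semicontinuity it is enough to check this at one point.

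\begin{prop}\label{prop:special}
For every $\eps>0$, the union of the special curves that do not satisfy \eqref{eq:n} is not Zariski dense in $X$.
\end{prop}

This implies Theorem \ref{thm:hodge}. Indeed, place the classes of type $(k,k)$ in degree $0$. The class that defines a Hodge curve remains of type $(k,k)$ when continued along $\widetilde C$. It has finite monodromy there, because it is integral and the polarization is definite on real classes of that type. So Hodge curves are special.

Assume that the proposition fails. We regard the sections $s$ of the offending curves as flat maps $B\to V\subset P$, and we write $\phi:=\pi s$. Let $Z$ be an irreducible component of the Zariski closure of the union of the $s(B)$ that dominates $X$. Then $Z\cap V\subset F^0$, and the curves $s(B)$ contained in $Z$ are dense in $Z$. From now on $s$ is one of them, chosen outside a proper closed subset of $Z$ that will be enlarged finitely many times.

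\begin{step}{\em The plaques cut out on $Z$ a foliation by curves $\mathcal F$, and $s(B)$ is tangent to it.}\smallskip\\
Let $Z^0\subset Z\cap V$ be a smooth dense Zariski open set on which $\pi$ is a submersion and $T_Z\cap\mathcal G$ has constant rank $k$. We may assume that $s(B)$ meets $Z^0$, and we set $B^0:=s^{-1}(Z^0)$. Since $s$ is flat, $k\ge1$. The fibres of $\pr|_{Z^0}$ are manifolds of dimension $k$ contained in $F^0$, so $k\le1$ by the definition of a special curve.
\end{step}

The map $\pr$ has constant rank on $Z^0$. So for $z\in Z^0$ over $x\in X$ it sends the germ of $Z$ at $z$ onto the germ at $z$ of a complex submanifold $Q\subset V_x$. Along $B^0$ this germ is invariant under parallel transport. Hence the spaces $T_{s(p)}Q$ form a local subsystem $\TT\subset\phi^*\VV$ on $B^0$. It extends to $B$, since $\pi_1(B^0)\to\pi_1(B)$ is surjective.

\begin{step}\label{st:short}{\em $\TT$ is short.}\smallskip\\
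A vector of $T_zQ$ is the covariant derivative of a holomorphic arc in $Z^0\subset F^0$. Therefore
\begin{equation}\label{eq:F1}
T\subset F^{-1}.
\end{equation}

Let $\mathfrak n_z\subset\End(V_{\R,x})$ be the space of real endomorphisms $a$ such that the vector field $v\mapsto av$ is tangent to the germ $Q$. By the identity principle, the $\mathfrak n_z$ form a real local subsystem $\mathfrak n$ of $\pi^*\End(\VV_\R)$ on $Z^0$. It extends to a smooth projective compactification of $Z^0$ that maps to $X$, so by GAGA the associated subbundle is algebraic. After shrinking $Z^0$ we may thus assume that $\dim(\mathfrak n_{z,\CC}\cdot z)$ is constant.

The spaces $\mathfrak n_\CC\cdot s$ form a local subsystem $\TT'\subset\TT$. It is stable under conjugation, because $\mathfrak n$ and $s$ are real. By \eqref{eq:F1},
$$T'\subset F^{-1}\cap\overline{F^{-1}}=V^{-1}\oplus V^0\oplus V^1.$$
So $\TT'$ is short by Lemma \ref{lem:short} (i). It remains to show that $\TT/\TT'$ has finite monodromy.

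Fix $z\in s(B^0)$ and let $G_z\subset\GL(V_{\R,x})$ be the group of the elements that fix $z$ and preserve the germ $Q$. This group contains the monodromy of $B$. It is real algebraic, because an element preserves $Q$ if and only if it preserves all its finite jets at $z$. Its Lie algebra is contained in $\mathfrak n_z$. If $a\in\operatorname{Lie}G_z$, the vector field $v\mapsto av$ on $Q$ is a section of the subbundle with fibres $\mathfrak n_{z,\CC}\cdot v$, and it vanishes at $z$. Differentiating at $z$ gives
$$a(T_zQ)\subset\mathfrak n_{z,\CC}\cdot z.$$
So the identity component of $G_z$, which has finite index, acts trivially on the fibre of $\TT/\TT'$.
\end{step}

Let $N$ be the quotient of $\phi^*T_X$ by the saturation of $T_B$. It has rank $n-1$ and
\begin{equation}\label{eq:N}
\deg\phi^*K_X\le2g(B)-2-\deg N.
\end{equation}
On $B^0$, the differential of $\pr$ identifies $s^*(T_Z/\mathcal F)$ with $T$. So $d\pi$ induces a rational map of vector bundles $\nu\colon T\dashrightarrow N$, which is surjective on $B^0$.

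\begin{step}\label{st:poles}{\em There is a closed subset $\Sigma\subset Z$ of codimension $\ge2$, independent of $s$, such that $\nu$ is holomorphic outside $s^{-1}(\Sigma)$.}\smallskip\\
Let $Y$ be the normalization of $Z\cap V$. Outside a closed subset of codimension $\ge2$, the variety $Y$ is smooth and $\mathcal F$ extends to a nonsingular foliation. Let $\Sigma$ be the closure in $Z$ of the image of this subset.

Lift $s$ to $Y$ and let $p\notin s^{-1}(\Sigma)$. Near the image of $p$ we can write $Y=\Delta\times Y'$, where the discs $\Delta\times\{y\}$ are the leaves. Then $\pr$ factors through a map $\beta\colon Y'\to V_x$, and near $p$ the curve lies in one disc $\Delta\times\{y_0\}$. Looking at nearby points of $B^0$, we see that $d\beta_{y_0}$ is an isomorphism onto the fibre of $\TT$. So a flat section $v$ of $\TT$ near $p$ equals $d\beta(w)$ for some $w\in T_{y_0}Y'$. Then $\nu(v)$ is the class of $d\pi(0,w)$, which is holomorphic at $p$.
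\end{step}

\begin{step}\label{st:order}{\em The poles of $\nu$ have order at most a constant $c$ independent of $s$.}\smallskip\\
Cover $Z$ by finitely many coordinate balls $O\subset P$ such that near $\overline O$ we have the projection $\pr$, coordinates $x_1,\dots,x_n$ pulled back from $X$, and generators $f_1,\dots,f_l$ of the ideal of $Z$. Let $J:=(\partial f_j/\partial x_a)$, the derivatives being taken along the plaques. Along $B$ the matrix $J$ kills $T_B$, and it has rank $n-1$ on $B^0$. So it defines a generically injective map $N\to\OO_B^{\,l}$. For a local section $v$ of $T$, tangency to $Z$ means that
$$J\,\nu(v)=-(\partial_vf_1,\dots,\partial_vf_l),$$
where $\partial_v$ is the derivative in the vertical direction $v$. The right hand side is holomorphic.

Let $p\in B$ with $s(p)\in O$, and let $h$ be a minor of $J$ of order $n-1$ such that $h\circ s$ is not identically zero near $p$. By Cramer's rule it is enough to bound the order of vanishing $k$ of $h\circ s$ at $p$. Since $B$ is \'etale over $\widetilde C$, the map $s$ is injective near $p$. So for small $t\ne0$ the equation $h=t$ has $k$ distinct solutions on the corresponding branch, all in $Z^0$. They are isolated points of a fibre of the map $(\pr,h)$ restricted to $Z\cap O$. By Gabrielov's theorem (\cite[Theorem 3.14]{BM}), the fibres of a map that is analytic near the closure of a relatively compact semianalytic set meet this set in a bounded number of connected components. There are finitely many pairs $(O,h)$, so $k$ is bounded.
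\end{step}

\begin{step}{\em Conclusion.}\smallskip\\
Let $E$ be the reduced divisor $s^{-1}(\Sigma)$. By Steps \ref{st:poles} and \ref{st:order}, $\nu$ is a generically surjective morphism $T\to N(cE)$. By Step \ref{st:short} and Lemma \ref{lem:short} (ii),
$$\deg N+(n-1)c\deg E\ge-(n-1)(2g(B)-2)^+.$$
Choose $a$ such that $L:=a\pi^*H+P_\infty$ is ample. Since $s(B)$ does not meet $P_\infty$, we have $\deg s^*L=a\deg\phi^*H$. Apply Lemma \ref{lem:count} with $M\ge(n-1)ca/\eps$, and take $s(B)\not\subset Z'$. Then \eqref{eq:N} gives
$$\deg\phi^*K_X\le n(2g(B)-2)^++\eps\deg\phi^*H.$$
Dividing by the degree of the \'etale cover $B\to\widetilde C$, we obtain \eqref{eq:n}. This contradiction proves Proposition \ref{prop:special}.\qed
\end{step}

\section{The proof of Theorem \ref{main}}\label{sec:proof}
\setcounter{step}{0}

Assume that (i) fails for infinitely many distinct $\rho$-defective curves $C_i$. We are going to show that infinitely many of them are special for one real two-step variation.

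Both defectiveness and the inequality are unchanged if we replace $S$ by a finite \'etale cover and each curve by a component of its preimage. So we may assume that $G$ is Zariski connected. We set $\Gamma:=\pi_1(S)$.

\begin{step}{\em There is a local system $\VV$ on $S$ that has, for every $i$, an unbounded flat section on a connected finite \'etale cover $B_i$ of $\widetilde C_i$.}\smallskip\\
Let $C$ be defective. We list four real representations of $\Gamma$, independent of $C$, and find in one of them an unbounded vector with finite orbit under $\pi_1(\widetilde C)$. Then we take for $\VV$ the complexification of their sum. In an algebraic representation of $G$, a vector with bounded $\Gamma$-orbit has bounded $G$-orbit, because $\Gamma$, and hence $G$, preserves a scalar product on the span of the orbit.

Let $R$ be the unipotent radical of $G$, let $L:=G/R$ and let $L_C\subset L$ be the Zariski closure of the image of $G_C$. By Proposition \ref{prop:simpson}, applied to a faithful representation of $L$, the group $L_C$ is reductive.

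Suppose first that $R\not\subset G_C$. Then the image $A_C$ of $R\cap G_C$ in the vector space $A:=R/[R,R]$ is a proper subspace. The group $G$ acts on $A$ by affine maps, through $A\rtimes L$. The induced action of $G_C$ on $A/A_C$ factors through a reductive group, so it has a fixed point $a_0$. For the same reason there is an $L_C$-equivariant linear section $j\colon A/A_C\to A$. Consider the space of affine maps $A\to A$, where $G$ acts affinely on the source and linearly on the target. The map $a\mapsto j(\bar a-a_0)$ is fixed by $G_C$, and its orbit under $R$ is unbounded.

Suppose now that $R\subset G_C$, so that $L/L_C$ is not compact. Let $\mathfrak h\subset\mathfrak l$ be the Lie algebras of $L_C\subset L$, and choose an $L_C$-equivariant projector of $\mathfrak l$ onto $\mathfrak h$. If its orbit in $\End(\mathfrak l)$ is unbounded, we are done. Otherwise it is annihilated by every noncompact simple ideal $\mathfrak m\subset\mathfrak l$, since $\mathfrak m$ has no nontrivial finite-dimensional unitary representation. Then $\mathfrak m$ normalizes $\mathfrak h$, so either $\mathfrak m\subset\mathfrak h$ or $[\mathfrak m,\mathfrak h]=0$. In the second case, any nonzero element of $\mathfrak m$ is a vector of the required kind in $\mathfrak l$.

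Finally, suppose that $\mathfrak h$ contains all the noncompact simple ideals. Then $\mathfrak h$ does not surject onto the Lie algebra of the maximal split torus quotient of $L$, for otherwise $L/L_C$ would be compact. So there is a nontrivial character $\chi\colon L\to\R^*$ with $|\chi|=1$ on $L_C$. The class $\alpha:=\log|\chi\rho|\in\Hom(\Gamma,\R)$ is nonzero and vanishes on $\pi_1(\widetilde C)$. We take the vector $(0,\alpha)$ in $\R\oplus\Hom(\Gamma,\R)$, with the action $\gamma(t,\beta)=(t+\beta(\gamma),\beta)$.
\end{step}

We say that a local system {\em detects} the curves if it has an unbounded flat section on infinitely many of the $B_i$.

\begin{step}\label{st:min}{\em If $\VV$ detects the curves, then so does a subquotient of $\VV$ which is an extension of a unitary local system $\UU$ by an irreducible local system $\WW$. If $\WW$ is not unitary, this subquotient can be taken without nonzero bounded vectors.}\smallskip\\
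Replace $\VV$ by a subquotient of minimal rank that detects the curves, and let $\WW\subset\VV$ be irreducible. By minimality, almost all the given sections become bounded in $\VV/\WW$. So the preimage of $(\VV/\WW)^b$ detects the curves, and therefore $\UU:=\VV/\WW$ is unitary.

If $\WW$ is not unitary, then $\VV^b$ injects into $\UU$. Since $\UU$ is semisimple, $\VV^b$ is a direct summand of $\VV$. A complement detects the curves, so $\VV^b=0$.
\end{step}

\begin{step}{\em We may assume that $\WW$ is a variation.}\smallskip\\
This is clear if $\WW$ is unitary, so assume that $\VV^b=0$. Discarding some indices, we have $H^0(B_i,\VV)\ne0$ for all $i$. By Proposition \ref{prop:simpson}, both properties hold for every $\VV_t$.

In the variety of representations of $\Gamma$ of the same rank as $\VV$, let $\mathcal R$ be the set of those having a nonzero flat section on every $B_i$. It is closed and invariant under conjugation, and so is each of its irreducible components. One component contains $\VV_t$ for a sequence of values $t\to0$. Its image in the character variety is closed, so it contains a representation $\VV_0$ whose semisimplification is a variation. Choose a smooth irreducible curve mapping to this component and passing through $\VV_0$ and through one of the $\VV_t$. Let $\mathcal A$ be its local ring at a point over $\VV_0$ and let $\tau$ be a uniformizer. We obtain a representation of $\Gamma$ on a free $\mathcal A$-module $M$, with $M/\tau M=\VV_0$.

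For each $i$, the invariants of $\pi_1(B_i)$ are nonzero at every point of the curve, hence at the generic point. So there is an invariant $m_i\in M\setminus\tau M$.

Let $\UU_0$ be an irreducible unitary constituent of $\VV_0$. The module $\Hom_\Gamma(\UU_0,M)$ is the kernel of a map between free $\mathcal A$-modules of finite rank. This map is injective, since $\Hom_\Gamma(\UU_0,\VV_t)=0$. It follows that for $k\gg0$ every $\Gamma$-homomorphism $\UU_0\to M/\tau^kM$ is zero modulo $\tau$. Choose $k$ that works for all $\UU_0$. Then every bounded vector of $M/\tau^kM$ is zero modulo $\tau$, so the $m_i$ are unbounded in $M/\tau^kM$.

Thus $M/\tau^kM$ detects the curves. Its constituents are those of $\VV_0$, so they are variations. It remains to apply Step \ref{st:min} to it.
\end{step}

\begin{step}\label{st:special}{\em Infinitely many $C_i$ are special for one real two-step variation.}\smallskip\\
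Apply Proposition \ref{prop:vhs} (iii) to the variation $\Hom(\UU,\WW)$ and to the class of the extension. We can write $V=W\oplus U$ with
$$D(w,u)=\Big(Dw+\sum_p\omega_pu,\ Du\Big).$$
Let $(w,u)$ be an unbounded flat section on $B_i$. The forms $\omega_pu$ on $B_i$ are closed and their sum is exact. By the uniqueness in Proposition \ref{prop:vhs} (iii), they are all zero. So $w$ is flat on $B_i$, and so are its homogeneous components $w^p$.

For each $p$ such that $W^p\ne0$ or $W^{p-1}\neq0$, consider the following three two-step variations on $S$, each with a flat section of degree $0$ on $B_i$:
\begin{itemize}
\item $\WW$, shifted so that $W^p$ has degree $0$, with the section $w^p$;
\item for $j=0,1$, the extension of $\UU$ by $\WW$ defined by $\omega_p$, graded so that $U$ and $W^{p-j}$ have degree $0$, with the section $(0,u)$.
\end{itemize}
For both values of $j$ this is a grading, because the $(1,0)$ part of $\omega_p$ takes values in $W^{p-1}$ and its $(0,1)$ part in $W^p$. Let $\VV'$ be the sum of all these variations and let $s'$ be the sum of the sections. Then $\VV'\oplus\overline{\VV'}$ is a real two-step variation independent of $i$, and $s:=(s',\overline{s'})$ is a real flat section of $F^0$ on $B_i$.

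Since $S$ is a surface, $C_i$ is special unless the flat extension of $s$ lies in $F^0$ on an open set, and hence on the whole universal cover of $S$. Suppose that it does. Being real, it then has degree $0$ everywhere. So the flat extension of $w^p$ stays in $W^p$, where the polarization is definite, and $w^p$ is bounded. The flat extension of $(0,u)$ for the connection defined by $\omega_p$ has its first component in $W^p\cap W^{p-1}=0$. So $\omega_p$ annihilates the flat extension of $u$, for every $p$, and $(0,u)$ is bounded in $\VV$. Therefore $(w,u)$ is bounded, a contradiction.
\end{step}

\begin{step}{\em Conclusion.}\smallskip\\
Infinitely many distinct curves are Zariski dense in $S$. So Step \ref{st:special} contradicts Proposition \ref{prop:special}, and (i) is proved.

If $S$ is of general type, choose $m$ such that $mK_S-H$ is effective. All but finitely many curves satisfy $0<HC\le mK_SC$. By (i), with $\eps'$ in place of $\eps$, all but finitely many defective curves then satisfy
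$$(1-m\eps')K_SC\le4(g(C)-1)^+.$$
For $\eps'$ small this forces $g(C)\ge2$ and gives (ii).\qed
\end{step}

\begin{proof}[Proof of Corollary \ref{cor:Z}]
We show that $\dim G_C=\dim G$ whenever $G/G_C$ is compact. The group $G_C$ is defined over $\mathbb Q$. By Chevalley's theorem it is the stabilizer of a line $\mathbb Qv$ in a representation of $\GL(r)$ over $\mathbb Q$. This representation has a lattice stable under $\GL(r,\Z)$, so $\pi_1(\widetilde C)$ acts on $v$ by $\pm1$, and so does $G_C$. If $G/G_C$ is compact, then $\Gamma v$ is bounded and discrete, hence finite. So a subgroup of finite index of $\Gamma$ maps into $G_C$.
\end{proof}

\section{Examples}\label{sec:examples}

The first example shows that the coefficients in Theorems \ref{main} and \ref{thm:hodge} are optimal. The other two prove Theorem \ref{thm:sharp}.

\begin{ex}[Hecke correspondences, cf.\ \cite{ACG}]\label{ex:hecke}
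Let $Y=\Gamma\backslash\mathbb H$ be a compact Shimura curve over $\mathbb Q$, with $\Gamma$ torsion free and small enough that $Y$ carries a universal family $\{A_y\}$ of abelian surfaces with quaternionic multiplication. For $\gamma_2,\dots,\gamma_n$ in the commensurator of $\Gamma$, the image of $z\mapsto(z,\gamma_2z,\dots,\gamma_nz)$ is a curve $C\subset X:=Y^n$. The projections $\widetilde C\to Y$ are \'etale, so
$$K_XC=n(2g(C)-2).$$
These curves are Zariski dense, because the commensurator is dense in $\mathrm{PSL}(2,\R)$. They are Hodge curves for the variation with fibres $\bigoplus_{j\ge2}\Hom(H_1(A_{y_1},\Z),H_1(A_{y_j},\Z))$. For $n=2$ they are defective for the uniformizing representation in $G=\mathrm{PSL}(2,\R)^2$, acting on its Lie algebra, since $G_C$ is a conjugate of the diagonal up to finite index.
\end{ex}

\begin{ex}[Albanese defective curves with $K_SC=4K_S^2+2g-2$]\label{ex:sharp}
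We start from a square-tiled surface of genus $2$. For $d\ge4$, consider the permutations
$$\alpha=(1\ 2\ \dots\ d-1),\qquad\beta=(1\ 2\ d).$$
They generate a $2$-transitive subgroup of $S_d$, and $\alpha\beta\alpha^{-1}\beta^{-1}=(1\ 2)(3\ d)$. So they define a cover $h\colon Y\to E$ of degree $d$ of an elliptic curve, branched only over $0$, with two simple ramification points. The curve $Y$ has genus $2$. The monodromy is primitive, so $h$ does not factor through a nontrivial isogeny, and the induced homomorphism from the Jacobian $J$ of $Y$ to $E$ has connected kernel $E_0$. Embed $Y$ in $J$ so that this homomorphism restricts to $h$. Then $Y$ is simply tangent to $E_0$ at $2$ points and meets it transversally at $d-4$ points.

In a symplectic space of dimension $4$, every plane has a Lagrangian complement. Choose one for $H_1(E_0,\mathbb F_2)\subset H_1(J,\mathbb F_2)$. Its preimage in $H_1(J,\Z)$ defines an isogeny $\psi\colon A\to J$ of degree $4$. Since $H_1(A,\Z)$ surjects onto $H_1(E,\Z)$, the curve $F:=\psi^{-1}(E_0)$ is connected. Since the intersection form of $Y$ is even on $H_1(A,\Z)$, the smooth curve $B:=\psi^{-1}(Y)$ is linearly equivalent to $2L$ for an ample $L$ with $L^2=2$. It is simply tangent to $F$ at $8$ points $p_1,\dots,p_8$, and meets it transversally at $4(d-4)$ points.

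Let $S\to A$ be the double cover defined by $B$ and $L$. Then $K_S$ is the pull-back of $L$, so it is ample, $K_S^2=4$ and $p_g(S)=q(S)=2$. Let $C\subset S$ be the preimage of $F$. It has $8$ nodes, and its normalization is a double cover of $F$ with $4(d-4)$ branch points. So $C$ is irreducible if $d>4$. If $d=4$, this cover is \'etale and is defined by $L|_F(-\sum p_j)$. The restriction $\Pic^0(A)[2]\to\Pic^0(F)[2]$ is surjective, so we can choose $L$ in such a way that the cover is connected.

In all cases $C$ is an Albanese defective curve of geometric genus $g=2d-7$, and
$$K_SC=BF=4d=4K_S^2+2g-2.$$
\end{ex}

\begin{ex}[Elliptic curves with $K_SC=4K_S^2$]
Take $d=4$ in Example \ref{ex:sharp} and pass to \'etale covers, as in \cite[Example 4.2]{MP}. The image of $\pi_1(\widetilde C)$ has index $2$ in $H_1(F,\Z)$, so it contains a primitive vector of $H_1(A,\Z)$. Hence for every $m\ge1$ there is a homomorphism $H_1(A,\Z)\to\Z/m$ which is surjective on $\pi_1(\widetilde C)$. Let $S'\to S$ be the corresponding \'etale cover. It is a double cover of an abelian surface branched on a smooth ample curve, so $q(S')=2$. The preimage $C'$ of $C$ is irreducible of geometric genus $1$, and
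$$K_{S'}^2=4m,\qquad K_{S'}C'=16m=4K_{S'}^2.$$
\end{ex}

\end{document}
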